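\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Qbar}{\overline{\mathbb{Q}}_p}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\tE}{\widetilde{\mathcal{E}}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cHom}{\mathcal{H}om}
\newcommand{\ctens}{\mathbin{\widehat{\otimes}}}
\newcommand{\ur}{\mathrm{ur}}
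\newcommand{\BdR}{B_{\mathrm{dR}}^+}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}

\title{Diagonalisability of crystalline representations in $p$-adic Lie towers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Bartlett proved that pseudo-Barsotti--Tate representations with cyclotomic-free reduction are potentially diagonalisable. We remove both hypotheses and also prescribe where the base change takes place. If $K_\infty/K$ is any $p$-adic Lie extension whose inertia group has dimension at least two, then every crystalline representation of $G_K$ is diagonalisable over a finite subextension of $K_\infty K^{\ur}$. In particular, an abelian base change suffices when $K\neq\Qp$.
\end{abstract}
\maketitle
\tableofcontents

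\section{Introduction}

\subsection{Overview}
Let $K/\Qp$ be finite, with $p$ any prime. We call a crystalline representation of $G_K$ over $\Qbar$ \emph{diagonalisable} if it has a lattice which is diagonalisable in the sense of \cite[\S1.4]{BLGGT}, that is, which shares a component of a crystalline deformation ring with a sum of characters. Every lattice with semisimple reduction then has this property (Lemma~\ref{components}). Potential diagonalisability, the hypothesis at $p$ in the automorphy lifting theorems of \cite{BLGGT}, asks for this over some unspecified finite extension of $K$.

Potential diagonalisability was proved for ordinary and Fontaine--Laffaille representations in \cite{BLGGT,GL}, and for two-dimensional potentially Barsotti--Tate representations in \cite{GK}, using \cite{Kis09,Gee}. Assuming the reduction is cyclotomic-free, Bartlett treated weights in $[0,p]$ for unramified $K$ \cite{Bar20}, and pseudo-Barsotti--Tate weights for any $K$ \cite{Bar}. Recently Bartlett, Le Hung and Levin \cite{BLL} treated dimension three with weights $(2,1,0)$ and $p\geq5$.

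The argument of \cite{Bar} needs only an unramified base change. For general weights this is not enough (Section~\ref{sharp}), so one would like to know which ramified extensions are. Our theorem has no hypothesis on the dimension, the weights or the reduction, and the tower is chosen before the representation.

\begin{theorem}\label{thmA}
Let $K_\infty/K$ be a Galois extension whose group is a $p$-adic Lie group with inertia subgroup of dimension $\geq2$. For every crystalline representation $V$ of $G_K$ there is a finite extension $L/K$ inside $K_\infty K^{\ur}$ such that $V|_{G_L}$ is diagonalisable.
\end{theorem}

\begin{corollary}\label{corB}
A crystalline representation $\rho:G_K\to\GL_d(\overline{\Z}_p)$ becomes diagonalisable, after inverting $p$, over each of the following:
\begin{enumerate}
\item some finite abelian extension of $K$ with $p$-power ramification index, if $K\neq\Qp$;
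\item the field $K(\zeta_n,p^{1/n})$, for some $n$;
\item a finite unramified extension of the field cut out by $\rho$ modulo $p^n$, for some $n$.
\end{enumerate}
\end{corollary}

Forgetting where $L$ lies gives potential diagonalisability of all potentially crystalline representations, which contains the potential diagonalisability theorem of \cite{Bar}. The point of Theorem~\ref{thmA} is the control over $L$.

The theorem is false in general if $K^{\ur}$ is omitted, or if the inertia group has dimension zero. The best possible statement would therefore allow dimension one, and so cyclotomic base change. We have not been able to prove or disprove this. Our method cannot reach it, for the reason given below.

\subsection{Method}
Put $M=K_\infty K^{\ur}$. Its completion $F$ is perfectoid, and we work on the Fargues--Fontaine curve of $F$. A Hodge filtration defines a $\BdR(F)$-lattice. We move this lattice in a family over a connected affinoid curve, in such a way that the modified vector bundle comes from a family of representations of $G_M$. This condition is open. So if $M$ is dense in $\BdR(F)$ we may replace the lattices by filtrations defined over a finite extension $L\subset M$. The result is a connected family of crystalline representations of $G_L$.

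This is a non-linear analogue of the work of Coates and Greenberg \cite{CG} on universal norms, in the form given to it by Ponsinet \cite{Pon}, where the same density hypothesis appears. Density holds for $\overline K$ by a theorem of Colmez \cite{Col}, and was studied for subfields in \cite{IZ}. We verify it for our $M$ in Section~\ref{density}. Berger \cite{Ber} has shown that it fails in dimension one.

Most of the work is caused by $F$ not being algebraically closed. Extensions between bundles of the same slope need not split, so we must first separate the slopes of Frobenius (Section~\ref{separating}). The residual representation of $G_M$ need not be trivial, so we must find a sum of characters which matches it (Section~\ref{diagonal}).

\section{Notation}

\subsection{General conventions}
Normalise valuations by $v(p)=1$, and fix a homomorphism $\Q\to\Qbar^\times$, $a\mapsto p^a$, extending the usual one on $\Z$. Let $C$ be the completion of $\overline K$. Let $M\subset\overline K$ contain $K^{\ur}$, write $F$ for its completion, and put $H=G_M$. A \emph{layer} is a finite extension of $K$ inside $M$. If $F$ is perfectoid, $\xi$ denotes a generator of the kernel of $\theta:W(\cO_{F^\flat})\to\cO_F$.

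\begin{definition}
We say $M$ is \emph{dense} if $F$ is perfectoid and $M$ is dense in the Banach space $\BdR(F)/\xi^n$ for every $n$.
\end{definition}

We assume $M$ is dense until Section~\ref{density}. Let $\Omega$ be the profinite set of $\Qp$-embeddings $M\to\Qbar$, with its invariant probability measure. The letter $\Sigma$ always denotes a compact open subset of $\Omega$, possibly empty.

\subsection{Coefficients}
The coefficient field $E\subset\Qbar$ is finite over $\Qp$, with uniformiser $\varpi$. We enlarge it freely. An \emph{arc} is the complement, in the closed unit disc over $E$ with coordinate $s$, of finitely many $E$-rational open discs which contain neither $0$ nor $1$. Arcs are geometrically integral affinoids. To \emph{shrink} an arc is to enlarge $E$ and remove more such discs.

We write $A$ either for $E$ or for the ring of functions on an arc, and $A^\circ$ for its unit ball. Put $A^+=\cO_E+\varpi A^\circ$. A representation on $A^n$ is \emph{residually constant} if it is given by a continuous homomorphism into $\GL_n(A^+)$.

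\begin{lemma}\label{avoid}
Let $k/E$ be a complete valued field with $v(k^\times)\subset\Q$ and residue field algebraic over $\mathbb F_p$. If $b\in k\smallsetminus\{0,1\}$ then, after shrinking the arc, $s-b$ is a unit in $k\ctens_EA$.
\end{lemma}
\begin{proof}
We can assume $|b|\leq1$. Put $\varrho=\min(|b|,|b-1|)$. The hypotheses on $k$ give $b_0\in\overline E\subset\overline k$ with $|b-b_0|<\varrho$. The open discs of radius $\varrho$ about the conjugates of $b_0$ contain neither $0$ nor $1$. Remove them.
\end{proof}

\subsection{Filtered modules}
A \emph{module} is a triple $D=(U,\Phi,\Fil)$, where $U$ is a finite dimensional $E$-vector space, $\Phi\in\GL(U)$, and $\sigma\mapsto\Fil_\sigma$ is a locally constant function from $\Omega$ to decreasing $\Z$-filtrations on $U$. The jumps of $\Fil_\sigma$ are the \emph{weights} at $\sigma$. If $\Fil_\sigma$ depends only on $\sigma|_L$ for a layer $L$, then $D$ defines the filtered $\varphi$-module $L_0\otimes_{\Qp}U$ over $L$, with Frobenius $\varphi\otimes\Phi$. The \emph{slope} of $D$ is
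\[
\frac1{\dim U}\Bigl(\int_\Omega\sum_w w\dim\gr^w_\sigma(U)\,d\sigma-v(\det\Phi)\Bigr).
\]
Subquotients by $\Phi$-stable subspaces carry the induced filtrations. We write $D_\Sigma$ for the module obtained by keeping $\Fil_\sigma$ for $\sigma\in\Sigma$ and making all weights zero elsewhere.

Call $D$ \emph{standard} if $\Phi$ is semisimple with eigenvalues in $p^{\Q}$. In this case the sub-$\varphi$-modules over any layer correspond to the $\Phi$-stable subspaces, and we use these to define stability, semistability and Harder--Narasimhan slopes. Call $D$ \emph{diagonal} if it is a direct sum of modules of rank one.

A \emph{family} over $A$ is defined in the same way, with $\Phi\in\GL(U\otimes A)$ and filtrations by direct summands of $U\otimes A$. Its fibres at $s=0,1$ are its \emph{ends}. If $g:\Omega\to\GL(U\otimes A)$ is locally constant, we put $gD=(U,\Phi,g\Fil)$. Fix $h\geq1$ bounding the absolute values of all weights under consideration, and put $N=2h$.

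\subsection{Period rings and bundles}\label{facts}
Fix a rational $r$ with $r<1<pr$ and put $I=[r,pr]$. Let $B_I$ be the usual period ring of $F^\flat$, completed for the norms $\|\sum p^n[x_n]\|_{r'}=\sup p^{-n}|x_n|^{r'}$ with $r'\in I$. Put
\[
R=B_I\ctens_{\Qp}A,\qquad R'=B_{[r,r]}\ctens_{\Qp}A,\qquad\widehat R=\varprojlim R/\xi^n.
\]
Restriction and Frobenius give two maps $R\to R'$, and both invert $\xi$. A \emph{bundle} over $A$ is a finite projective $R$-module $\cG$ with an isomorphism between its two base changes to $R'$. We write $H^0(\cG)$ and $H^1(\cG)$ for the kernel and cokernel of $\varphi-1:\cG\to\cG\otimes_RR'$. Extensions of bundles are classified by $H^1$ of $\cHom$. For $\alpha\in A^\times$ let $\cO[\alpha]$ be $R$ with Frobenius $\alpha\varphi$, and put $\cO=\cO[1]$. A subscript $C$ means that $F$ is replaced by $C$. For a representation $V$ of $H$ on $A^n$ put $\underline V=(R_C\otimes_AV)^H$.

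Since $B_I/\xi^n=\BdR(F)/\xi^n$, the ring $\widehat R$ is an $M\otimes_{\Qp}A$-algebra. Each $\Sigma$ therefore defines an idempotent of $\widehat R$, and a divisor contained in $\xi=0$. For a family $D$ put
\[
\Xi=\widehat R\otimes_EU,\qquad\Lambda=\sum_w\xi^{-w}\widehat R\cdot\Fil^w\subset\Xi[1/\xi].
\]
For $g\in\GL(\Xi)$ let $\cE(D,g)$ be the bundle obtained from $(R\otimes_EU,\varphi\otimes\Phi)$ by replacing the lattice $\Xi$ along $\xi=0$ with $g\Lambda$. It depends only on $g$ modulo $\xi^N$. Put $\cE(D)=\cE(D,1)$.

We use the following known results.
\begin{enumerate}
\item[(a)] The ring $B_I$ is a principal ideal domain. Its residue fields at maximal ideals are perfectoid, with tilts finite over $F^\flat$. Also $B_{I,C}^H=B_I$. See \cite[Chapters 3 and 7]{FF}.
\item[(b)] The ring $R$ is noetherian \cite[Theorem 4.10]{Ked}. Every maximal ideal of $R$ has non-zero intersection with $B_I$, by the Nullstellensatz of \cite{Wea}.
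\item[(c)] Bundles over $E$ are the vector bundles on the Fargues--Fontaine curve $X_{F^\flat}\otimes_{\Qp}E$, with the same cohomology \cite[\S6.3]{KL}. They have Harder--Narasimhan filtrations, and we normalise slopes so that $\cO[\alpha]$ has slope $-v(\alpha)$. The semistable bundles of slope $0$ are the $\underline V$, with $V$ a continuous $E$-representation of $H$ \cite[Chapter 9]{FF}.
\item[(d)] We have $H^0(\cO_C)=A$ and $H^1(\cO_C)=0$. This follows from the case of $\Qp$-coefficients \cite[Chapter 8]{FF}, since $\ctens_{\Qp}A$ is exact.
\item[(e)] A module $D$ over a layer $L$ is weakly admissible if and only if $\cE(D)$ is semistable of slope $0$. In that case $\cE(D)=\underline{V(D)}$, where $V(D)=H^0(\cE(D)_C)$ is the crystalline representation of $G_L$ attached to $D$. See \cite{CF} and \cite[Chapter 10]{FF}.
\end{enumerate}
By (e) and twisting, a standard $D$ has the same slopes as $\cE(D)$. Changing the filtration on a set of small measure changes these slopes by a small amount. For weakly admissible $D$ we write $\overline V(D)$ for the semisimplified reduction of $V(D)|_H$.

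\section{Paths of crystalline representations}

\subsection{Positive bundles}

\begin{lemma}\label{descent}
Let $V=A^n$ be a residually constant representation of $H$, and let $c>1$. There is a matrix $e$ over the $p$-adic completion of $W(\cO_{C^\flat})\otimes_{\Z_p}A^\circ$ whose columns lie in $\underline V$, and which is invertible over $R_C$ with $\|e^{-1}\|<c$. In particular $\underline V$ is a bundle with basis $e$, and $\underline V_C=V\otimes\cO_C$.
\end{lemma}
\begin{proof}
Let $\overline V$ be the constant reduction of $V$, and let $\mathfrak m$ be the maximal ideal of the ring of integers of $\overline{F^\flat}$. As $F^\flat$ is perfect, the trace from any finite extension is surjective on maximal ideals. Hence $H^1(H,\mathfrak m\otimes_{\mathbb F_p}\overline V)=0$.

By Hilbert~90, $\overline{F^\flat}\otimes\overline V$ has an invariant basis, which we scale to lie in $\mathfrak m\otimes\overline V$. The vanishing lets us lift it to invariant vectors with coordinates in $W(\mathfrak m)\otimes A^\circ/\varpi^j$, successively for all $j$. The limit $e$ satisfies $ee^*\equiv[u]$ modulo $\varpi$, for some integral matrix $e^*$ and some non-zero $u\in\cO_{F^\flat}$. Applying $\varphi^{-m}$ replaces $u$ by $u^{1/p^m}$. For large $m$ we have $\|[u]^{-1}\|<\min(c,|\varpi|^{-1})$, which gives the lemma.
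\end{proof}

\begin{definition}
A bundle is \emph{positive} if it is a successive extension of bundles $\underline V\otimes\cO[\alpha]$, with $V$ residually constant and $\|\alpha^{-1}\|<1$. It is \emph{pure} if it is isomorphic to $\underline V\otimes\cO[p^a]$, with $V$ residually constant and $a\in\Q$.
\end{definition}

By (c), a bundle over $E$ with positive slopes is positive. The next proof adapts the argument of \cite[\S6.2]{KL}.

\begin{lemma}\label{vanishing}
If $\cG$ is positive then $H^1(\cG)=0$, and $H^0(\cG)$ generates $\cG$ over $R$.
\end{lemma}
\begin{proof}
Together the two assertions pass to extensions, so take $\cG=\underline V\otimes\cO[\alpha]$. All $\varphi^j(e)$ with $j\in\Z$ have norm $\leq1$. Every element of $\cG\otimes R'$ is a sum of terms $a[b]e_i$, with $a\in A$, $b\in F^\flat$ and $\|a\||b|^r\to0$. For $x=[b]e_i$, the equation $(\alpha\varphi-1)y=x$ is solved by
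\[
y=-\sum_{j\geq0}\alpha^j\varphi^j(x)\quad\text{if }|b|\leq\tfrac12,\qquad y=\sum_{j\geq1}\alpha^{-j}\varphi^{-j}(x)\quad\text{if }|b|>\tfrac12.
\]
In both cases $\|y\|$ is at most a constant times $|b|^r$. So $H^1(\cG)=0$.

Now work in the residue field at a maximal ideal of $R$. This is a complete valued field by (a) and (b), and $|\alpha|>1$ in it. Choose $b$ so that $t=|[b]|$ satisfies $t^{-(p-1)/p}<|\alpha|<t^{-(p-1)}$. Then there is $c>1$ with $|\alpha|^jt^{p^j}\leq t/c$ for all $j\neq0$. Take $e$ as in Lemma~\ref{descent} for this $c$. The columns of $y=\sum_{j\in\Z}\alpha^j\varphi^j([b]e)$ lie in $H^0(\cG)$, and $|[b]^{-1}e^{-1}y-1|<1$. So they span the fibre.
\end{proof}

\subsection{Approximation}

\begin{definition}
A \emph{path} is a family $D$ over an arc with $\cE(D)$ pure. Two modules are \emph{linked} if they are joined, up to isomorphism, by a finite chain of paths.
\end{definition}

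\begin{proposition}\label{approx}
Let $D$ be a family over an arc, and suppose $\cE(D,g)$ is pure.
\begin{enumerate}
\item If $g'$ is close enough to $g$ modulo $\xi^N$ then $\cE(D,g')$ is pure.
\item There is a locally constant $g':\Omega\to\GL(U\otimes A)$ such that $g'D$ is a path. If given matrix entries of $g-1$ vanish at $s=0$, or at $s=1$, or on given compact open subsets of $\Omega$, we can require the same of $g'-1$.
\end{enumerate}
\end{proposition}
\begin{proof}
Twisting $\Phi$, assume $\cE(D,g)=\underline V$. Let $P$ be the Banach $A$-module of global sections, over $C$, of the modification with lattice $\xi^{-h}\Xi$. The map
\[
\Psi_g:P\to\xi^{-h}\Xi_C/\Lambda_C,\qquad y\mapsto g^{-1}y
\]
depends continuously on $g$ modulo $\xi^N$. By (d) it is surjective with kernel $V$. We have $P\subset\xi^{-N}R_C\otimes_AV$. So a continuous linear form $\xi^{-N}B_{I,C}\to\Qp$ with $1\mapsto1$ gives a continuous $A$-linear retraction $\kappa:P\to V$. Then $(\Psi_g,\kappa)$ is an isomorphism of Banach modules, and so is $(\Psi_{g'},\kappa)$ for $g'$ near $g$.

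It follows that $V'=H^0(\cE(D,g')_C)$ is free, with a basis close to that of $V$. The matrices of the $H$-action in this basis are uniformly close to those for $V$. As $\GL_n(A^+)$ is open, $V'$ is residually constant. The bundles $\cE(D,g)$ and $\cE(D,g')$ have the same determinant. So the determinant of $V'\otimes\cO_C\to\cE(D,g')_C$ is an element of $H^0(\cO_C)=A$ close to $1$, and this map is an isomorphism. Taking $H$-invariants proves (1).

For (2), approximate the entries of $g-1$ modulo $\xi^N$ by elements of the dense subring $M\otimes A$ of $R/\xi^N$. To preserve the vanishing conditions, first take out the relevant idempotents and factors $s$ and $s-1$. The resulting $g'$ is invertible over $F\ctens A$, and hence over $M\otimes A$.
\end{proof}

In particular, if $D$ is a semistable standard module and $x$ is a small enough nilpotent element of $L\otimes\operatorname{End}(U)$, for a fixed layer $L$, then $(1+sx)D$ is a path. We call it a \emph{small perturbation} of $D$.

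\subsection{Components of deformation rings}
Write $\rho\sim\rho'$ if two crystalline representations $G_L\to\GL_d(\overline\Z_p)$ connect in the sense of \cite[\S1.4]{BLGGT}. This means that they lie on one geometric component of one of the crystalline deformation rings of \cite{Kis08}. It is an equivalence relation on conjugacy classes, and is preserved by restriction to open subgroups.

\begin{lemma}\label{components}
\leavevmode
\begin{enumerate}
\item Let $\rho$ be a residually constant representation of $G_L$ over an arc, whose fibres are all crystalline of one Hodge type. Then $\rho_0\sim\rho_1$.
\item Any two lattices with semisimple reduction in a crystalline representation connect.
\item If a weakly admissible $D$ is linked to a diagonal module, then $V(D)$ is diagonalisable over a layer.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Modulo $\varpi^jA^\circ$, the representation $\rho$ is defined over a finite local subring of $A^+/\varpi^jA^\circ$. It therefore comes from a map from the framed deformation ring to $A$. As $A$ is reduced and Jacobson, this map factors through the crystalline quotient. As $A$ is geometrically integral, its fibres lie on one component.

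(2) Write the lattices as $T=\bigoplus T_k$ and $T'=\bigoplus\varpi^kT_k$. The sums over $k\leq k_0$ are stable in $T/\varpi$, and the sums over $k\geq k_0$ are stable in $T'/\varpi$. We may alter the decomposition by maps $T_k\to T_j$ with $j<k$. This realises any splitting of the first filtration and has no effect on $T'/\varpi$. The same holds with $T$ and $T'$ exchanged. By semisimplicity we can thus make the gradings of both reductions stable. Conjugating by $y^k$ on $T_k$ then gives a residually constant family over $|\varpi|\leq|y|\leq1$. This annulus is an arc, via $y=1+(\varpi-1)s$, so (1) applies.

(3) Consider a path $D_A$ of slope $0$. For a large layer $L$, the group $G_L$ acts continuously on $H^0(\cE(D_A)_C)=A^d$. By (e), the fibres are the crystalline representations attached to the fibres of $D_A$. The group $H=\bigcap G_L$ maps into the open subgroup $\GL_d(A^+)$, and so does $G_L$ once $L$ is large. Put the reduction in block triangular form with absolutely irreducible blocks. Conjugating by a constant diagonal matrix whose entries have small valuations then makes it semisimple. By (1) and (2), all lattices with semisimple reduction at the two ends connect. Now choose one $L$ for all the paths in the chain.
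\end{proof}

\subsection{The main theorem}

\begin{theorem}[Main theorem]\label{main}
If $M$ is dense, then every crystalline representation of $G_K$ is diagonalisable over a layer of $M$.
\end{theorem}
\begin{proof}[Proof assuming Proposition~\ref{induction}]
Over a layer of residue degree $f$, a $\varphi$-module with coefficients in $\Qbar$ is determined by the conjugacy class of $\varphi^f$. After an unramified extension, the eigenvalues of $\varphi^f$ on $D_{\mathrm{crys}}(V)$ lie in the divisible group $p^{\Q}(1+\mathfrak m_{\overline\Z_p})$. Taking an $f$-th root, we get $V=V(D)$ with $\Phi=\Phi_0\gamma$. Here $\Phi_0$ is semisimple with eigenvalues in $p^\Q$, the matrix $\gamma$ commutes with $\Phi_0$, and $\gamma\equiv1$ modulo $\varpi$ in a suitable eigenbasis of $\Phi_0$.

Put $\gamma_s=\gamma+s(1-\gamma)$, and let $D_A=(U,\Phi_0\gamma_s,\Fil)$ over the unit disc. Since $\varphi-1$ is surjective on $\overline{\mathbb F}_p$, successive approximation gives an invertible matrix $k_s$ over $W(\overline{\mathbb F}_p)\ctens A^\circ$ which commutes with $\Phi_0$ and satisfies $\gamma_s\varphi(k_s)=k_s$. Then $\cE(D_A,k_sk_0^{-1})$ is isomorphic to the constant bundle $\cE(D)$. By Proposition~\ref{approx}, $D$ is linked to a standard module. This is linked to a diagonal module by Proposition~\ref{induction}, and Lemma~\ref{components} finishes the proof.
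\end{proof}

\section{Deforming extensions}

Throughout this section $U=U'\oplus U''$ is a $\Phi$-stable decomposition. We write $D'$ for the submodule on $U'$, and $D''$ for the quotient. So $\cE(D)$ is an extension of $\cE(D'')$ by $\cE(D')$, and so is $\cE(D,1+x)$ for every $x\in\Hom(\Xi'',\Xi')$.

\subsection{Extension classes via lattices}

\begin{lemma}\label{realise}
Let $D$ be a family over an arc with $\cG_\Sigma=\cHom(\cE(D''_\Sigma),\cE(D'_\Sigma))$ positive. Let $\cV$ be an extension of $\cE(D'')$ by $\cE(D')$ which has the same class as $\cE(D)$ at the points of $J\subset\{0,1\}$. Then $\cV\cong\cE(D,1+x)$ as extensions, for some $x\in\Hom(\Xi'',\Xi')$ which vanishes on $\Sigma$ and at the points of $J$.
\end{lemma}
\begin{proof}
Put $\cG=\cHom(\cE(D''),\cE(D'))$ and $q=\prod_{i\in J}(s-i)$. As $H^1$ is right exact, the difference of the two classes is represented by an element of $q(\cG\otimes R')=q(\cG_\Sigma\otimes R')$. By Lemma~\ref{vanishing} this element is $(\varphi-1)y$ with $y\in q\cG_\Sigma$. Thus $\cV$ is $\cE(D)$ with its Frobenius conjugated by $1\pm y$. Changing the sign of $y$ if necessary, $\cV\cong\cE(D,1+y)$. On $\Sigma$ the map $y$ sends $\Lambda''$ into $\Lambda'$, so it does not move $\Lambda$. Off $\Sigma$ it sends $\Xi''$ into $\Xi'$. Take $x=0$ on $\Sigma$, and $x=y$ elsewhere.
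\end{proof}

\subsection{Subbundles of corank one}

\begin{lemma}\label{bertini}
Let $\cS$ and $\cV$ be bundles of ranks $d-1$ and $d$ over an arc, with $\cG=\cHom(\cS,\cV)$ positive. For $i=0,1$ there exist inclusions of subbundles $\iota_i:\cS_i\to\cV_i$. After shrinking, any such pair extends to an inclusion of a subbundle $\iota:\cS\to\cV$.
\end{lemma}
\begin{proof}
Suppose $\iota_0,\iota_1$ are given. Since $H^1(\cG)=0$, they lift to some $\iota\in H^0(\cG)$. We may alter $\iota$ by elements of $\Pi=s(s-1)H^0(\cG)$. Let $\mathfrak a(\iota)\subset R$ be the ideal of maximal minors. No prime contains both $\mathfrak a(\iota)$ and $s(s-1)$. At a prime not containing $s(s-1)$, the $E$-vector space $\Pi$ spans the fibre of $\cG$, and so is Zariski dense in it. We can therefore impose non-empty Zariski open conditions at finitely many such primes at once.

First arrange that $\iota$ has full rank at the minimal primes of $R$. Next choose $\gamma\in\Pi$ with the following two properties.
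\begin{itemize}
\item It has full rank at the finitely many height one primes containing $\mathfrak a(\iota)$.
\item At each minimal prime, $\iota+c\gamma$ has full rank for every $c$ in the algebraic closure of the residue field.
\end{itemize}
The second holds for general $\gamma$, because matrices of lower rank have codimension two. It implies that the ideal $\mathfrak a(\iota+c\gamma)$ of $R[c]$ contains some $\delta\in R$ lying in no minimal prime. At each of the finitely many height one primes containing $\delta$, one of $\iota$ and $\gamma$ has full rank. Hence so does $\iota+c\gamma$, for all but finitely many $c\in E$. We may thus assume that all primes containing $\mathfrak a(\iota)$ have height $\geq2$.

By (a) and (b), a maximal ideal of $R$ contains a prime element $z$ of $B_I$, and $R/z$ is a one-dimensional affinoid algebra over $B_I/z$. So $\dim R\leq2$, and $\mathfrak a(\iota)$ cuts out finitely many closed points. Their residue fields are finite over fields $B_I/z$, so they satisfy the hypotheses of Lemma~\ref{avoid}. Applying that lemma to the images of $s$ removes these points.

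The same argument over $A=E$, with $\Pi=H^0(\cG)$, proves that $\iota_0$ and $\iota_1$ exist, since then $\dim R=1$.
\end{proof}

\subsection{Moving an extension}

\begin{proposition}\label{transport}
Let $D_0$ be weakly admissible, with $\dim U''=1$ and $U'\neq0$. Let $D'$ and $D''$ be families over an arc whose fibres at $0$ are $D'_0$ and $D''_0$. Assume that
\begin{itemize}
\item $\det\Phi'\det\Phi''$ is constant;
\item $\cE(D')^\vee$ is positive;
\item $\cHom(\cE(D''_\Sigma),\cE(D'_\Sigma))$ is positive for some $\Sigma$.
\end{itemize}
Then, after shrinking, there is a path starting at $D_0$ which has Frobenius $\Phi'\oplus\Phi''$ and is an extension of $D''$ by $D'$. If $D_1$ is a weakly admissible extension of $D''_1$ by $D'_1$, with Frobenius $\Phi'_1\oplus\Phi''_1$ and $\overline V(D_1)\cong\overline V(D_0)$, the path can be chosen to end at $D_1$.
\end{proposition}
\begin{proof}
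We first choose a residually constant representation $V$ of $H$ with constant determinant. If $D_1$ is not given, let $V$ be the constant family $V(D_0)$.

If $D_1$ is given, choose bases in which $V(D_0)|_H$ and $V(D_1)|_H$ are integral and congruent modulo $\varpi$. They have the same determinant, and together they define a representation over $\cO_E[[X]]/X(X-\varpi)$. The group $H=G_{F^\flat}$ has $p$-cohomological dimension at most one, so its homomorphisms lift along surjections with pro-$p$ kernel \cite[I.3.4 and II.2.2]{Ser}. We can therefore lift to $\cO_E[[X]]$, keeping the determinant in $\cO_E^\times$. Setting $X=\varpi s$ gives $V$, with fibres $V(D_0)$ and $V(D_1)$.

Put $J=\{0\}$ in the first case and $J=\{0,1\}$ in the second. For $i\in J$ we have $D_i=(1+x_i)(D'_i\oplus D''_i)$, for some locally constant $x_i:\Omega\to\Hom(U'',U')$. Interpolating the $x_i$ gives an extension $D$ of $D''$ by $D'$ with these fibres. It need not be a path.

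By Lemma~\ref{bertini} there is a subbundle $\cE(D')\subset\underline V$ extending the given ones on $J$. Comparing determinants, the quotient is isomorphic to $\cE(D'')$. After shrinking, we can scale this isomorphism by a unit of $A$ so that it too is the given one on $J$. Lemma~\ref{realise} now gives $\underline V\cong\cE(D,1+x)$, with $x$ vanishing on $J$. Apply Proposition~\ref{approx}(2).
\end{proof}

\section{Separating the slopes of Frobenius}\label{separating}

To apply Proposition~\ref{transport} with $\Sigma=\emptyset$, we need the eigenvalue of $\Phi$ of largest valuation to be simple. We arrange this in the present section. Throughout, $D$ is standard and stable of slope $0$, with $d=\dim U\geq2$.

\subsection{Cuts}

\begin{definition}
A \emph{cut} of $D$ is a pair $(\Sigma,U')$, with $U'\subsetneq U$ stable under $\Phi$, such that
\begin{enumerate}
\item $\Phi$ acts on $U''=U/U'$ by its eigenvalue of largest valuation;
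\item $U''$ has only one weight at each $\sigma\in\Sigma$;
\item every slope of $D'_\Sigma$ is greater than the slope of $D''_\Sigma$.
\end{enumerate}
Its \emph{rank} is $\dim U''$.
\end{definition}

Cuts exist: take $\Sigma=\emptyset$, and let $U'$ be the sum of the other eigenspaces. For a cut, $\cE(D''_\Sigma)$ is a sum of copies of one line bundle, so $\cHom(\cE(D''_\Sigma),\cE(D'_\Sigma))$ is positive. We identify $U''$ with a $\Phi$-stable complement of $U'$.

\begin{lemma}\label{refine}
If $(\Sigma,U')$ is a cut and $U''$ has more than one weight at some $\sigma$, then $D$ has a cut of smaller rank.
\end{lemma}
\begin{proof}
Let $w$ be the smallest of these weights. Add to $\Sigma$ a neighbourhood of $\sigma$, of small measure, on which $\Fil$ is constant. Condition (3) still holds for $U'$ and each of the slopes of $U''$. The last Harder--Narasimhan quotient of $D''_\Sigma$ is now $U''/\Fil_\sigma^{w+1}$. Replace $U'$ by the kernel of the map from $U$ to this quotient.
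\end{proof}

\subsection{Creating a second weight}
When Lemma~\ref{refine} does not apply, we move the filtration into special position on a small part of $\Omega$.

\begin{proposition}\label{escape}
Let $(\Sigma,U')$ be a cut of rank $n\geq2$, and suppose $U''$ has only one weight at every $\sigma$. Then $D$ is linked, by paths with $\Phi$ constant, to a module which agrees with $D$ on $\Sigma$ and in which $U''$ has more than one weight at some $\sigma$.
\end{proposition}
\begin{proof}
\emph{Step 1: linear algebra.} By stability $U'\neq0$, the slopes of $D'$ are negative, and that of $D''$ is positive. Let $m$ be the smallest slope of $D'$. Let $U_1\subset U'$ be the part with slopes $>m$, and put $U_2=U'/U_1$. The slope of $U_2$ is less than that of $U''$ in $D$, but greater in $D_\Sigma$. So there is $\sigma\notin\Sigma$ at which $U_2$ has a weight smaller than the weight $w$ of $U''$. In other words,
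\begin{equation}\label{notcontained}
U'\not\subset\Fil^w_\sigma+U_1.
\end{equation}

Choose coordinates $\beta=(\beta_1,\dots,\beta_n)$ on $U''$. Let $U_3\subset U$ be the common kernel of $\beta_2,\dots,\beta_n$, and let $U_4\subset U_3$ be the part with slopes $>m$. If $U_4\subset U'$ then $U_4=U_1$, which is impossible because $U_3/U_1$ has slope $>m$. So we can choose $\gamma_0\in U_4$ with $\beta_1(\gamma_0)=1$. Choose a rational $\ell>m$ smaller than the slopes of $U_4$, and put $\cL=\cO[p^{-\ell}]$.

Let $\Sigma_2$ be a neighbourhood of $\sigma$, disjoint from $\Sigma$, on which $\Fil$ is constant. Put $\widetilde D=D_{\Omega\smallsetminus\Sigma_2}$. Write $\tE$, $\tE'$ and $\tE_i$ for the bundles it defines on $U$, $U'$ and $U_i$. There is an exact sequence
\[
0\to\tE'\xrightarrow{\ \iota\ }\tE\xrightarrow{\ \beta\ }\cR^n\to0
\]
with $\cR$ a line bundle. Take $\Sigma_2$ so small that $\tE_2$ has slopes $<\ell$ and $\tE_4(-N\Sigma_2)$ has slopes $>\ell$.

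By \eqref{notcontained}, a small perturbation on $\Sigma_2$ by an element of $\Hom(U'',U')$ ensures that $\gamma_0\notin\Fil^w_\sigma+U_1$. This does not change $\widetilde D$. Choose a linear form $\eta$ on $U$ which kills $\Fil^w_\sigma+U_1$ and has $\eta(\gamma_0)=1$. Put $\psi_0=\beta_1-\eta$, so that $\psi_0(\gamma_0)=0$.

\emph{Step 2: two sections.} By Lemma~\ref{vanishing} there is $\gamma:\cL\to\tE_4$ with $\gamma\equiv\gamma_0$ modulo $\xi^N$ on $\Sigma_2$. Then $\beta\gamma=(a,0,\dots,0)$, where $a:\cL\to\cR$ is congruent to $1$ on $\Sigma_2$. Let $Z$ be the finite set of zeros of $a$ on the curve.

Let $\cP$ be the sheaf of maps $\psi:\tE\to\cR$ such that $\psi\gamma=0$ and $\psi\iota=a\chi$ for some $\chi:\tE'\to\cL$ which factors through $\tE_2$. The map $\psi\mapsto\chi$ gives an exact sequence
\[
0\to\cO^{n-1}\to\cP\to\cHom(\tE_2,\cL)\to0.
\]
Indeed, split $\beta$ locally and write $\gamma=(\gamma',a,0,\dots,0)$. The preimages of $\chi$ are then the maps $(a\chi,-\chi\gamma',*,\dots,*)$.

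So $\cP$ has slopes $\geq0$. Let $\cP^+$ be the part with positive slopes. The cokernel of $\cO^{n-1}\to\cP/\cP^+$ is semistable of slope $0$ and is a quotient of a positive bundle, so it vanishes. Hence $\cP^+$ surjects onto $\cHom(\tE_2,\cL)$. Choose a non-empty $\Sigma_1\subset\Sigma_2$ with $\cP^+(-N\Sigma_1)$ positive. Then there is $\psi\in H^0(\cP^+)$ with $\chi\equiv\psi_0|_{U'}$ modulo $\xi^N$ on $\Sigma_1$.

At $z\in Z$ the value of $\gamma$ lies in the fibre of $\tE'$. So $\kappa_z=\chi\gamma(z)$ is defined in the residue field at $z$, and depends linearly on the value of $\psi$ in the fibre of $\cP^+$. We may add to $\psi$ any section of $\cP^+(-N\Sigma_1)$, and these sections generate at $z$. We can therefore assume $\kappa_z\neq-1$ for all $z\in Z$.

\emph{Step 3: a family of exact sequences.} Put
\[
\iota_s=\iota+s\gamma\chi,\qquad\beta_s=\beta-s(\psi,0,\dots,0).
\]
Away from $Z$ the map $u_s=1+s\gamma a^{-1}\psi$ is a unipotent automorphism of $\tE$, with $\iota_s=u_s\iota$ and $\beta_s=\beta u_s^{-1}$. So $(\iota_s,\beta_s)$ is a complex which is exact away from $Z$. The local formulae of Step~2 show that both maps have full rank at $z\in Z$ wherever $1+s\kappa_z\neq0$. By Lemma~\ref{avoid}, over a suitable arc we obtain an exact sequence of bundles
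\[
0\to\tE'\xrightarrow{\ \iota_s\ }\tE\xrightarrow{\ \beta_s\ }\cR^n\to0.
\]

\emph{Step 4: the path.} Lemma~\ref{realise} gives an isomorphism of extensions $j:\tE\to\cE(\widetilde D,1+x)$, with $x$ vanishing on $\Sigma$ and at $s=0$. In particular $j\iota_s=\iota$. Composing with a constant automorphism in $1+\Hom(\cR^n,\tE')$, we can assume $j=1$ at $s=0$. On $\Sigma_2$ both bundles have lattice $\Xi$. Restoring the lattice $\Lambda$ there shows that the constant pure bundle $\cE(D)$ is isomorphic to $\cE(D,g_1)$, where $g_1=j$ on $\Sigma_2$ and $g_1=1+x$ elsewhere.

Now work on $\Sigma_1$, modulo $\xi^N$. The form $\psi_1=\psi-\psi_0$ kills $U'$ and $\gamma_0$, so
\[
j=(ju_s)(1-s\gamma_0\psi_1)\cdot(1-s\gamma_0\psi_0).
\]
The first two factors are the identity on $\Xi'$. Let $D_A$ be the family with filtration $(1-s\gamma_0\psi_0)\Fil$ on $\Sigma_1$, and $\Fil$ elsewhere. We have shown that $\cE(D_A,g)$ is pure for some $g$ which equals $1$ at $s=0$, equals $1$ on $\Sigma$, and is the identity on $\Xi'$ over $\Sigma_1$. Proposition~\ref{approx}(2) gives a path $g'D_A$, where $g'$ has the same three properties.

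This path starts at $D$ and is constant on $\Sigma$. Finally, $\beta_1(1-\gamma_0\psi_0)=\eta$ kills $\Fil^w_\sigma$, while $\beta_i(1-\gamma_0\psi_0)=\beta_i$ for $i\geq2$. Since $\Fil^w_\sigma$ surjects onto $U''$, at $s=1$ the image of $\Fil^w$ in $U''$ is a hyperplane at every point of $\Sigma_1$. As $n\geq2$, there are at least two weights there.
\end{proof}

\subsection{Moving an eigenvalue}

\begin{definition}
Let $b\in\Q$. Standard modules are \emph{linked below $b$} if they are joined by a chain of paths, each with the following properties. Its ends are standard, $\det\Phi$ is constant, and $\Phi$ is diagonal in some basis of $U$, with entries of valuation $<b$ at every point of the arc.
\end{definition}

\begin{corollary}\label{simple}
Suppose the eigenvalues of $\Phi$ have valuation $<b$. Then $D$ is linked below $b$ to a module which either is not stable, or has a simple eigenvalue of largest valuation.
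\end{corollary}
\begin{proof}
Apply Lemma~\ref{refine} and Proposition~\ref{escape} repeatedly, noting that the latter preserves the cut. Unless we meet a module which is not stable, we reach one with a cut $(\Sigma,U')$ of rank one.

For a small rational $\epsilon>0$ put $\lambda=1+(p^\epsilon-1)s$, and work on the arc $|\lambda|\geq|p^\epsilon|$. Multiply $\Phi$ by $\lambda^{-1}$ on $D'$ and by $\lambda^{d-1}$ on $D''$. Since $D'$ has negative slopes, these families satisfy the hypotheses of Proposition~\ref{transport} when $\epsilon$ is small. At $s=1$ the eigenvalue on $U''$ has strictly larger valuation than those on $U'$.
\end{proof}

\section{Degenerating to a diagonal module}\label{diagonal}

\subsection{Matching the residual representation}

\begin{proposition}\label{target}
Let $D$ be standard and stable of slope $0$, with $d\geq2$, and fix an eigenbasis for $\Phi$. There is a weakly admissible diagonal module $D^\circ$, with the same $\Phi$ and with $\overline V(D^\circ)\cong\overline V(D)$, which has the following property. For some locally constant map $t$ from $\Omega$ to the diagonal torus, $tD$ is the other end of a small perturbation of $D^\circ$.
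\end{proposition}
\begin{proof}
Replacing $K$ by a layer, assume $\Fil_\sigma$ depends only on $\tau=\sigma|_K$. Each ordering $w$ of the basis defines a flag. Passing to the associated graded turns $\Fil_\tau$ into a diagonal filtration, with weight vector $m^w_\tau\in\Z^d$. The two filtrations differ by a unipotent matrix preserving the flag, and the torus conjugates this matrix arbitrarily close to $1$. So it suffices to choose an ordering for each $\sigma$, in a locally constant way, such that the resulting diagonal module $D^\circ$ is weakly admissible and has the right reduction.

Let $\nu\in\Q^d$ be the vector of valuations of the eigenvalues. For $n=(n_{\tau,w})$ put $S(n)=\sum n_{\tau,w}m^w_\tau$. Consider the polytope of all $S(n)/[K:\Qp]$ with $n_{\tau,w}\geq0$ and $\sum_wn_{\tau,w}=1$. It lies in the hyperplane where the coordinates have the same sum as those of $\nu$. Given a linear form which is not constant on this hyperplane, choose $w$ so that its coefficients are in decreasing order. By stability, the proper partial sums of $[K:\Qp]^{-1}\sum_\tau m^w_\tau-\nu$ in this order are negative. By partial summation, the form is negative on this vector. So $\nu$ is an interior point of the polytope in the hyperplane. In particular $S(\vartheta)=[K:\Qp]\nu$, for some positive rational numbers $\vartheta_{\tau,w}$ with $\sum_w\vartheta_{\tau,w}=1$.

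Let $q=p^{f_K}$ be the order of the residue field of $K$. Identify the residue fields of $M$ and $\Qbar$, so that $\tau$ induces the $p^{a(\tau)}$-th power map, with $0\leq a(\tau)<f_K$. Put $S'(n)=\sum p^{a(\tau)}n_{\tau,w}m_\tau^w$. Let $Y$ be the lattice of integral $n$ with $\sum_wn_{\tau,w}=0$ for each $\tau$. As the polytope has an interior point, $S'(Y)$ has finite index in the lattice $\Z^d_0$ of vectors with sum zero.

Take a layer $L_1$ whose ramification index $e$ over $K$ is large. Let $L/L_1$ be unramified, with residue degree $f$ over $K$. The embeddings of $L$ above $\tau$ fall into $f$ groups of size $e$. The $j$-th group, for $0\leq j<f$, induces the $p^{a(\tau)}q^j$-th power map on residue fields. Suppose that we use the ordering $w$ for $n_{j,\tau,w}$ members of this group. All summands of $D^\circ$ have slope $0$ if
\begin{equation}\label{cond1}
\textstyle\sum_jn_j=fe\vartheta.
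\end{equation}
Identify the mod $p$ characters of $I_L=I_{L_1}$ with $\Z_{(p)}/\Z$, using the inverses of the fundamental characters. Crystalline characters are products of Lubin--Tate characters on inertia. So the reduction of $V(D^\circ)|_{I_L}$ is given by the vector $\sum_jq^jS'(n_j)/(q^f-1)$. Let $x\in(\Z_{(p)}/\Z)^d$ describe the semisimplified reduction of $V(D)|_{I_{L_1}}$. As $H\subset I_{L_1}$, it is enough to satisfy \eqref{cond1} and
\begin{equation}\label{cond2}
\textstyle\sum_jq^jS'(n_j)/(q^f-1)\equiv x\pmod{\Z^d}.
\end{equation}

In what follows, bounded means bounded independently of $L_1$ and $f$. Choose an integral $n^0$ with $\sum_wn^0_{\tau,w}=e$ and $n^0-e\vartheta$ bounded. Comparing determinants shows that $x-S'(n^0)/(q-1)$ has coordinate sum zero. As $\Z_{(p)}/\Z$ is divisible, $S'$ maps $Y\otimes\Z_{(p)}/\Z$ onto $\Z_0^d\otimes\Z_{(p)}/\Z$. Expanding a preimage in base $q$ gives, for suitable $f$, bounded $y_j\in Y$ such that the $n^0+y_j$ satisfy \eqref{cond2}.

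We may replace $f$ by any multiple, repeating the $y_j$ periodically. This does not change the bounded vector
\[
\bar\delta=\bigl(e\vartheta-n^0-f^{-1}\textstyle\sum_jy_j\bigr)/(q-1)\in Y\otimes\Q.
\]
So we can assume $f\bar\delta\in Y$, and write it as a sum of bounded elements $\delta_j\in Y$, indexed by $j\in\Z/f$. Put $n_j=n^0+y_j+q\delta_j-\delta_{j-1}$. Then \eqref{cond1} holds. So does \eqref{cond2}, because $\sum_jq^j(q\delta_j-\delta_{j-1})=(q^f-1)\delta_{f-1}$. Finally $n_j-e\vartheta$ is bounded, so all entries of $n_j$ are positive once $e$ is large.
\end{proof}

\subsection{The induction}

\begin{proposition}\label{induction}
Let $D$ be standard and semistable, and suppose the eigenvalues of $\Phi$ have valuation $<b$. Then $D$ is linked below $b$ to a diagonal module.
\end{proposition}
\begin{proof}
We induct on $d$, the case $d=1$ being trivial. Twisting $\Phi$, assume the slope is $0$.

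Suppose $D$ is not stable. Then $D=(1+x)(D'\oplus D'')$, with $D'$ and $D''$ semistable of slope $0$ and of smaller rank. Rescaling $U'$ makes $x$ as small as we like, so a small perturbation joins $D$ to $D'\oplus D''$. Now apply the inductive hypothesis to each summand in turn. We are thus finished whenever we meet a module which is not stable.

By Corollary~\ref{simple} we can now assume that $D$ is stable and that the eigenvalue of largest valuation $b'$ is simple. Let $U''$ be its eigenline, and let $U'$ be the sum of the other eigenspaces. The slopes of $D'$ are negative. Choose a $\Phi$-stable splitting of the Harder--Narasimhan filtration of $D'$. Then $D'=u\gr D'$, with $u$ unipotent for this filtration, and the family $(u+s(1-u))\gr D'$ has ends $D'$ and $\gr D'$. By induction, each graded piece is linked below $b'$ to a diagonal module.

We obtain a chain of families on $U'$, leading from $D'$ to a diagonal module. For each of them $\det\Phi'$ is constant, and the dual of the associated bundle is positive. As the eigenvalues on $U'$ have valuation $<b'$, the bundle $\cHom(\cE(D''_\emptyset),\cE(D'_\emptyset))$ is positive as well. Apply Proposition~\ref{transport} to these families in turn, keeping $D''$ constant. This reduces us to the case where $D'$ is diagonal, and we can again assume $D$ is stable.

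Apply Proposition~\ref{target} to a basis made of a diagonalising basis of $D'$ and a vector of $U''$. The torus preserves the filtrations on $D'$ and $D''$, so $tD$ is another extension of $D''$ by $D'$. It is weakly admissible, and $\overline V(tD)\cong\overline V(D^\circ)\cong\overline V(D)$. The last part of Proposition~\ref{transport}, with $D'$ and $D''$ constant and $\Sigma=\emptyset$, gives a path from $D$ to $tD$. A small perturbation then leads to $D^\circ$.
\end{proof}

\section{Density of Lie towers}\label{density}

Let $M=K_\infty K^{\ur}$ be as in Theorem~\ref{thmA}. We show that $M$ is dense.

\subsection{Ramification}
Let $\Gamma=\operatorname{Gal}(M/K^{\ur})$, which has dimension $\delta\geq2$. Choose an open normal uniform subgroup $\Gamma_0$, and put $\Gamma_m=\Gamma_0^{p^m}$. Let $L_m$ be the completion of the fixed field of $\Gamma_m$. With $W=W(\overline{\mathbb F}_p)$, write its ring of integers as $\cO_m=W[\pi_m]=W[X]/P_m$, where $P_m$ is Eisenstein. The closure of $M$ in each $\BdR(F)/\xi^n$ contains $L_m$. We drop the index from $\pi_m$ and $P_m$ when possible. We write $O(p^m)$ for an integral multiple of $p^{m-c}$, with $c$ independent of $m$.

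Sen's theorem \cite{Sen} says that $\Gamma^{(me_K+c)}\subset\Gamma_m\subset\Gamma^{(me_K-c)}$ for some $c$. Here we use the upper numbering, and $e_K$ is the absolute ramification index of $K$. Put $G=\Gamma/\Gamma_m$. We need two consequences.
\begin{enumerate}
\item[(i)] The formula $\int(1-1/|G^{(t)}|)\,dt$ for the different gives $v(P'(\pi))=m+O(1)$. In particular $M$ is deeply ramified \cite{CG}, so $F$ is perfectoid.
\item[(ii)] For each $i$ there is $c_i>0$ such that $v(\gamma\pi/\pi-1)\geq c_i$ for all large $m$ and all $\gamma\in\Gamma_{m-i}$. Indeed, $\gamma\in G^{(t)}$ for $t=(m-i)e_K-c$. The corresponding lower index is at least $[G:G^{(t-1)}]$, which is at least a constant times $p^{\delta(m-i)}$. On the other hand, $\deg P$ is a constant times $p^{\delta m}$.
\end{enumerate}

Write $P'=p^{n_m}u$, with $u\in W[X]$ not divisible by $p$. Then $v(u(\pi))<1$ and $n_m=m+O(1)$. Choose $b\in W[X]$ with $bu\equiv p$ modulo $P$, and put $\partial=b\frac d{dX}$. This induces a derivation of $\cO_m/p^l$ whenever $l\leq n_m$. Let $\Tr$ be the trace to $W[1/p]$, and put
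\[
\tr(x)=p^{-n_m}\Tr(x)=\Tr\bigl(xu(\pi)/P'(\pi)\bigr)\in W\qquad(x\in\cO_m).
\]
For $\deg x<\deg P$, Euler's formula gives $\tr(\partial x)=p\Tr(x'(\pi)/P'(\pi))=0$. So $\partial$ is skew-adjoint for the pairing $\tr(xy)$ on $\cO_m/p^l$.

\subsection{Solving $\partial^kQ=1$ approximately}

\begin{lemma}\label{primitive}
For all $k,j\geq1$ there is $c$ such that $p^c\in\partial^k(\cO_m/p^{c+j})$ for all large $m$.
\end{lemma}
\begin{proof}
Suppose not. Then for each $c$ there is an $m$ with $n_m\geq c+j$, and a linear form $\cO_m/p^{c+j}\to W/p^{c+j}$ which kills the image of $\partial^k$ but not $p^c$. The pairing $\Tr(xy/P'(\pi))$ is perfect and $u(\pi)$ divides $p$. So $p$ times this form is $y\mapsto\tr(zy)$ for some $z$. We have $v(\tr z)\leq j$, and skew-adjointness gives $p\partial^kz=0$.

Let $c\to\infty$, and write $x\to0$ if $v(x)\to\infty$. Pass to a subsequence on which each of $z,\partial z,\dots,\partial^kz$ either tends to $0$ or has bounded valuation. For some $i\geq0$, the valuation of $\partial^iz$ is at most a fixed integer $a$, while $\partial^{i+1}z\to0$. We show that $\tr z\to0$, which is a contradiction.

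Suppose $i\geq1$. Choose $y$ with $y\partial^iz=p^a$. Then $\partial y\to0$, so $x=y\partial^{i-1}z$ satisfies $\partial x-p^a\to0$. Hence $\partial^k(x^k)-k!p^{ak}\to0$. Since $\tr(z\partial^k(x^k))=0$, we get $\tr z\to0$.

Suppose $i=0$; compare the computation in \cite[\S3]{Ber}. Lift $z$ to $\sum a_l\pi^l$, with $a_l\in W$ and $l<\deg P$. As $\partial z\to0$, we have $la_l\to0$ uniformly in $l$. Fix $n\geq1$. By (ii) there is $t$, independent of $m$, such that $\Gamma_{m-n}$ fixes $\pi^{p^t}$ modulo $p^{\delta n}$. Eventually $z$ is congruent modulo $p^{\delta n}$ to a polynomial in $\pi^{p^t}$. Its trace to $L_{m-n}$ is then congruent to $p^{\delta n}z$, and so to $0$. Therefore
\[
v(\tr z)\geq\delta n+n_{m-n}-n_m=(\delta-1)n+O(1).
\]
As $\delta\geq2$ and $n$ is arbitrary, $\tr z\to0$.
\end{proof}

\subsection{Density}

\begin{proposition}\label{dense}
The field $M$ is dense.
\end{proposition}
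\begin{proof}
We show that $\xi^k$ lies in the closure of $M$ in $\BdR(F)/\xi^{k+1}$, for every $k\geq1$. This closure is a ring, so it then contains $F\xi^k$, and the proposition follows by induction on $k$.

Lift $\pi$ to $\tilde\pi\in W(\cO_{F^\flat})$. Then $\xi_m=P(\tilde\pi)$ generates $\ker\theta$. For $Q\in W[X]$ we have
\[
Q(\pi)=\sum_{l=0}^k\frac{(-\xi_m)^l}{l!}\Bigl(\Bigl(\frac1{P'}\frac d{dX}\Bigr)^lQ\Bigr)(\tilde\pi)\quad\text{in }\BdR(F)/\xi^{k+1}.
\]
This holds by Hensel's lemma, because the right hand side is a $W$-algebra homomorphism which kills $P$ and lifts $X\mapsto\pi$. The inverse of $u(\tilde\pi)$ is bounded independently of $m$. Also $p/u-b\in u^{-1}PW[X]$, so this function and its first $k$ derivatives are $O(p^m)$ at $\pi$. Hence
\begin{equation}\label{taylor}
(-1)^kk!\,p^{k(n_m+1)}Q(\pi)=\xi_m^k\,(\partial^kQ)(\pi)+O(p^m).
\end{equation}

Fix $j\geq1$. We claim that for large $m$ there is $g\in W[X]$ with $g'=O(p^m)$, such that $\xi\equiv g(\pi)\xi_m$ modulo $(p^j\xi,\xi^2)$. Fix $i$ with $n_i\geq j$, and fix $y\in\bigcup\cO_m$ with $\xi\equiv y\xi_i$. Write $y=f_1(\pi)$ and $\pi_i=f_2(\pi)$, with $f_1,f_2\in W[X]$ of degree $<\deg P$. A fixed power of $p$ kills $dy$ and $d\pi_i$ in $\Omega^1_{\cO_m/W}=(\cO_m/P'(\pi))\,d\pi$. So $f_1'$ and $f_2'$ are $O(p^m)$. Write $P_i(f_2)=Pf_3$. Differentiating shows $f_3'=O(p^m)$. Since $p^j$ divides $P_i'$, we have $\xi_i\equiv P_i(f_2(\tilde\pi))\equiv f_3(\pi)\xi_m$. So $g=f_1f_3$ proves the claim.

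Lemma~\ref{primitive} gives $Q_0\in W[X]$ with $(\partial^kQ_0)(\pi)\equiv p^c$ modulo $p^{c+j}$, where $c$ is independent of $m$. Apply \eqref{taylor} to $Q=g^kQ_0$, and divide by $p^c$. For large $m$ this gives an element of $L_m$ congruent to $\xi^k$ modulo $p^j$.
\end{proof}

\section{Applications}

\subsection{Diagonalisability over prescribed fields}
Theorem~\ref{thmA} follows from Theorem~\ref{main} and Proposition~\ref{dense}.

\begin{proof}[Proof of Corollary~\ref{corB}]
If $K\neq\Qp$, local class field theory provides a totally ramified $\Z_p^2$-extension $K_\infty/K$. This gives (1). For (2), take $K_\infty=K(\mu_{p^\infty},p^{1/p^\infty})$.

For (3), let $K_\infty$ be the field cut out by $\rho$. Theorem~\ref{thmA} applies unless the image of inertia has dimension $\leq1$. In that case the Lie algebra of $\rho(G_K)$ has dimension $\leq2$, and so is solvable. The kernel of $\rho$ modulo $p^n$ then acts by upper triangular matrices in some basis, for large $n$. Rescale this basis so that the entries above the diagonal are divisible by $\varpi$. Multiplying the $(i,j)$ entry by $s^{j-i}$ gives a family to which Lemma~\ref{components}(1) applies. Its fibre at $0$ is a sum of characters.
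\end{proof}

\subsection{Necessity of the hypotheses}\label{sharp}
The field $K^{\ur}$ cannot be omitted from Theorem~\ref{thmA}. An absolutely irreducible reduction is tamely ramified, so it stays irreducible over every totally ramified pro-$p$ extension.

Nor can we allow inertia of dimension zero. Take $K=\Q_5$, and let $V=V_{7,a}$ be the two-dimensional crystalline representation with weights $0$ and $6$ and trace of Frobenius $a$, in the conventions of \cite{BG}. Take $0<v(a)<1$. By \cite{BG}, the reduction of $V$ is induced from $\omega_2^2$, where $\omega_f$ denotes a fundamental character of level $f$.

Suppose $V$ is diagonalisable over the unramified extension of degree $f$. Then $\omega_2^2=\prod_{i\in J}\omega_f^{6\cdot5^i}$ for some $J\subset\{0,\dots,f-1\}$. So $x=\sum_{i\in J}5^i/(5^f-1)$ satisfies $6x\equiv1/12$ modulo $\Z$. As $0\leq x\leq1/4$, this forces $x=1/72$ or $x=13/72$. In base $5$ these are $0.0013\ldots$ and $0.04\ldots$, whereas $x$ has only the digits $0$ and $1$. So $V$ is diagonalisable over no unramified extension.

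\end{document}
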